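\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Crit}{\mathrm{Crit}}\newcommand{\const}{\mathrm{const}}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Metrics on the torus whose geodesic flows admit integrals of arbitrary degree in momenta, and counterexamples to Kozlov's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all possible degrees of irreducible polynomial integrals of geodesic flows on the two-torus, in both signatures. In signature $(+,-)$ the degree is $1$ or $2$. Hence Matveev's list of linearly and quadratically integrable metrics on closed surfaces contains all polynomially integrable ones. In the Riemannian case the degree is $1,2,3,4$ or $6$, and the degrees $3,4,6$ are realized by real-analytic metrics. This disproves Kozlov's conjecture. We also determine the conformal classes in which these degrees occur.
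\end{abstract}

\section{Introduction}
\subsection{Definitions and the statement of the problem}

Let $g$ be a $C^\infty$ metric, Riemannian or of signature $(+,-)$, on a closed connected surface $M$, and let $H=\frac12\sum g^{ij}p_ip_j$. An \emph{integral of degree $n$} is a smooth function on $T^*M$ that Poisson commutes with $H$ and is a homogeneous polynomial of degree $n$ on each cotangent space. The integrals of all degrees span an algebra $\cA(g)\supseteq\R[H]$. An integral is \emph{nontrivial} if it is not in $\R[H]$. On a flat torus $\cA(g)$ is generated by two linear integrals, so we concentrate on nonflat metrics.

\medskip\noindent{\bf Problem.} {\it Describe $\cA(g)$ for metrics on the torus. In particular, what can the least degree of a nontrivial integral be?}
\medskip

Degrees $1$ and $2$ are understood. For Riemannian metrics this is due to Kolokoltsov \cite{Kol}, Kiyohara \cite{Kio}, and Babenko and Nekhoroshev \cite{BN}. For signature $(+,-)$ it is the main result of Matveev \cite{M}. In both signatures the metric has a Killing field or is globally Liouville.

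For Riemannian tori, a conjecture of Kozlov says that the least degree is never greater than $2$; see \cite{KD,BKF,T} and \cite[\S10.2]{BuM}. Kozlov and Denisova \cite{KD} proved it when the conformal factor is a trigonometric polynomial. Bialy and Mironov \cite{BM1,BM2} wrote the problem as a system of hydrodynamic type. They showed that in degrees $3$ and $4$ new examples can arise only where this system is hyperbolic. Further partial results are in \cite{Sh,HMS,He}. As far as we know, the conjecture was open in every degree $\ge3$, and so was its analogue in signature $(+,-)$.

\subsection{Metrics of signature $(+,-)$ whose geodesic flows admit polynomial integrals}

Our first result removes the restriction on the degree from the main theorem of \cite{M}.

\begin{Th}\label{lor}
Let $g$ be a nonflat metric of signature $(+,-)$ on a closed connected surface. Then $\cA(g)=\R[H]$, or $\cA(g)=\R[H,F_0]$ for an integral $F_0$ of degree $1$ or $2$.
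\end{Th}

We assume neither completeness nor analyticity, and the null foliations may have Reeb components.

\subsection{Riemannian metrics on the torus whose geodesic flows admit polynomial integrals}

In higher degrees the two signatures behave differently. We say that a lattice $\Gamma\subset\R^2=\C$ is of \emph{type $n$} if, after a rotation, each of the lines $\R e^{ij\pi/n}$, $j\in\Z$, contains a nonzero vector of $\Gamma$. Types $3$ and $6$ both mean that the ratio of the generators of $\Gamma$ lies in $\Q(\sqrt{-3})$. Type $4$ means that it lies in $\Q(\sqrt{-1})$.

\begin{Th}\label{riem}
Let $g$ be a nonflat Riemannian metric on $\C/\Gamma$, conformal to $|dz|^2$. Then $\cA(g)=\R[H]$, or $\cA(g)=\R[H,F_0]$ for an integral $F_0$ of degree $n\in\{1,2,3,4,6\}$. If $n\ge3$, then $\Gamma$ is of type $n$.
\end{Th}

Both restrictions are sharp.

\medskip\noindent{\bf Model Example.} Let $n\in\{3,4,6\}$ and let $\Gamma$ be of type $n$, rotated as above. Put
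$$e_j=(\cos\tfrac{j\pi}n,\sin\tfrac{j\pi}n),\qquad \nu_j=(-\sin\tfrac{j\pi}n,\cos\tfrac{j\pi}n),$$
and define $L_j>0$ by $\Gamma\cdot\nu_j=L_j\Z$. In \S\ref{constr} we construct, for small $\varepsilon$, metrics on $\R^2/\Gamma$ of the form
\begin{equation}\label{model}
g_\varepsilon=\Bigl(1+\frac{2\varepsilon}{n^2}\sum_{j=0}^{n-1}\cos\frac{2\pi\, q\cdot\nu_j}{L_j}+O(\varepsilon^2)\Bigr)|dq|^2,\qquad q\in\R^2 .
\end{equation}

\begin{Th}\label{exist}
The metrics $g_\varepsilon$ are real-analytic. For all small $\varepsilon\ne0$, the geodesic flow of $g_\varepsilon$ has a nontrivial integral of degree $n$ and no nontrivial integral of lower degree.
\end{Th}

We do not give normal forms for \emph{all} metrics with integrals of degree $3$, $4$ or $6$.

Several ideas below come from earlier work. The role of the critical values of the integral on the fibres is taken from \cite{BM1}. Lemma \ref{nonreal} extends to all degrees a statement proved in \cite{BM2} for degrees $3$ and $4$. Its proof treats nonreal momenta in the spirit of the transport twistor space of \cite{BP}. The angles $j\pi/n$ already appear in \cite{KD}. Our construction is an instance of Tsarev's generalized hodograph method \cite{Ts} in Krichever's form \cite{Kr}, and the use of this method here was suggested in \cite{BM2}. What we add to it is a choice of data that makes the solution doubly periodic.

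\section{Applications}
\subsection{Application I: all polynomially integrable closed surfaces of signature $(+,-)$}

By \cite[Theorems 2 and 4]{M}, a nonflat torus of signature $(+,-)$ with a nontrivial integral of degree $\le2$ is a quotient of $\R^2$ by a lattice of translations, with the metric
\begin{equation}\label{list}
(X(x)-Y(y))(dx^2-dy^2)\qquad\text{or}\qquad K(y)dx^2+2L(y)dxdy+M(y)dy^2 .
\end{equation}
Together with Theorem \ref{lor} this gives the following.

\begin{Cor}
A nonflat metric of signature $(+,-)$ on the torus has a nontrivial integral of some degree if and only if it is one of the metrics \eqref{list}. A metric of signature $(+,-)$ on a closed surface with three functionally independent polynomial integrals is flat.
\end{Cor}

\subsection{Application II: Kozlov's conjecture}

Liouville metrics have quadratic integrals, so Theorems \ref{riem} and \ref{exist} give the following.

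\begin{Cor}
There are real-analytic metrics on the torus, arbitrarily close to a flat one, that are integrable by a cubic integral, have no Killing field, and are not Liouville. Kozlov's conjecture fails in a conformal class if and only if the modulus of the class lies in $\Q(\sqrt{-1})$ or $\Q(\sqrt{-3})$.
\end{Cor}

In particular, the folklore conjecture that every integrable metric on the torus is Liouville (see \cite{He}) is false.

\section{Local theory}\label{local}
\subsection{The complexified energy level}

We write $g=4f\,dxdy$ with $f>0$. In the Riemannian case $x=z$ and $y=\bar z$. In signature $(+,-)$ we pass to a finite normal cover that is a torus with oriented null foliations, and $x,y$ are local null coordinates compatible with the orientations. We return to the original surface in \S\ref{descent}.

Let $Y$ be the bundle of complex covectors $p$ with $g^{-1}(p,p)=1$. Its points are
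$$p=\lambda\,dx+\frac f\lambda\,dy,\qquad\lambda\in\C^* .$$
In signature $(+,-)$ the coordinate $\lambda$ is defined up to a positive factor. When we compare sizes, we fix this factor globally. The restrictions to $Y$ of the (complex) integrals of degree $n$ are the Laurent polynomials $F=\sum A_i\lambda^i$, with $|i|\le n$ and $i\equiv n\bmod 2$, that satisfy
\begin{equation}\label{X}
\cX F:=\lambda F_y+\frac f\lambda F_x+f_xF_\lambda=0 .
\end{equation}
In terms of the coefficients,
\begin{equation}\label{chain}
\partial_yA_i+f\,\partial_xA_{i+2}+(i+2)f_xA_{i+2}=0 .
\end{equation}
Everything is symmetric under $x\leftrightarrow y$, $\lambda\leftrightarrow f/\lambda$. The equation for Killing tensors is of finite type (see e.g.\ \cite{KM}), so:
\begin{itemize}
\item[(FT)] an integral whose coefficients vanish to infinite order at one point is zero.
\end{itemize}

Let $Y_\R\subset Y$ be given by $|\lambda|^2=f$ in the Riemannian case and by $\lambda^2\in\R$ in signature $(+,-)$. We call its points \emph{real}. In signature $(+,-)$ it consists of the unit level of $g$ and $i$ times the unit level of $-g$; the two parts are treated alike.

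\subsection{Two elementary lemmas}

\begin{Lemma}\label{sect}
Let $k$ be a section of $Y$ on which $F$ is constant and $F_\lambda\neq0$. Then $k$ is a closed $1$-form. If $k$ is defined on the whole torus and is nowhere real, then every integral is constant on $k$.
\end{Lemma}
\begin{proof}
On $k$, equation \eqref{X} reads $\lambda_y=(f/\lambda)_x$. So $k$ is closed and $\cX$ is tangent to it. The restriction of any integral to $k$ is therefore annihilated by $\lambda\partial_y+(f/\lambda)\partial_x$. If $k$ is nowhere real, this field defines a complex structure on the torus, and holomorphic functions on a closed surface are constant.
\end{proof}

\begin{Lemma}\label{killing}
Let $g$ be nonflat and let $K\ne0$ be a Killing field. Every integral that commutes with $p(K)$ lies in $\R[H,p(K)]$.
\end{Lemma}
\begin{proof}
A metric with a null Killing field is flat. So on some open set $g=E(y)dx^2\pm dy^2$ with $K=\partial_x$ and $E'\ne0$. Write the integral as $P+p_yQ$, where $P,Q$ are polynomials in $p_x,H$ with coefficients depending on $y$. Comparing geodesics with opposite $p_y$, we see that $P$ and $(2H-p_x^2/E(y))Q^2$ do not depend on $y$. If $Q\ne0$, the second polynomial would have infinitely many distinct irreducible factors. So $Q=0$, and (FT) finishes the proof.
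\end{proof}

\section{Construction of the Model Example and the proof of Theorem \ref{exist}}\label{constr}

This section does not depend on the later ones. We look for $g=\rho(q)^2|dq|^2$ and write unit covectors as $p=\rho(\cos\theta,\sin\theta)$, with $\theta\in\C/2\pi\Z$. The index $j$ runs over $\Z/2n\Z$.

\subsection{Critical values as parameters}

Consider the real trigonometric polynomials $\rho^n\cos n\theta+(\text{harmonics }n-2,n-4,\dots)$ close to $\cos n\theta$. They depend on $n$ parameters. Each has simple critical points $\theta_j$ close to $j\pi/n$, with critical values $(-1)^jr_j$, where $r_{j+n}=r_j$.

The numbers $r=(r_0,\dots,r_{n-1})$ are analytic coordinates on this family near $(1,\dots,1)$. Indeed, a variation of $\cos n\theta$ that vanishes at all points $j\pi/n$ is a multiple of $\sin n\theta$, hence zero. We write $F_r$, $\rho(r)$ and $\theta_j(r)$.

Let $D_j$ be the closed disc of radius $\delta=1/(10n)$ about $j\pi/n$. For $r_j$ and $s$ close to $1$, Rouch\'e's theorem shows that
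$$s\cos n\tau=F_r(\theta)$$
has a unique solution $\tau$ close to $\theta$, holomorphic in $\theta$ outside the discs. Put
$$P(\theta;r,s)=s^{1/n}(\cos\tau,\sin\tau).$$
This vector has three properties.
\begin{itemize}
\item[(P0)] Locally it is a function of $F_r(\theta)$ and $s$ only. It is odd under $\theta\mapsto\theta+\pi$, and $P-p\to0$ as $|\Im\theta|\to\infty$.
\item[(P1)] $P\cdot e_j$ extends holomorphically to $D_j$, with zero derivative at $\theta_j(r)$.
\item[(P2)] If $s=r_j$, then $P\cdot\nu_j$ extends holomorphically to $D_j$.
\end{itemize}
The limit in (P0) follows from $se^{\pm in\tau}=\rho^ne^{\pm in\theta}(1+O(e^{-2|\Im\theta|}))$ as $\Im\theta\to\mp\infty$. For the other two, put $\tau'=\tau-j\pi/n$. Then
$$P\cdot e_j=s^{1/n}\cos\tau',\qquad P\cdot\nu_j=s^{1/n}\sin\tau',\qquad \cos n\tau'=(-1)^jF_r/s .$$
For small $\tau'$, $\cos\tau'$ is a holomorphic function of $\cos n\tau'$, which gives (P1). If $s=r_j$, the only zero of $1-(-1)^jF_r/s$ near $D_j$ is a double zero at $\theta_j$. So $\sin(n\tau'/2)$ extends holomorphically to $D_j$, which gives (P2).

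\subsection{The equations for the metric}

Let $R_j(t)=1+\varepsilon\cos(2\pi t/L_j)$. For $u\in\R^n$ put $u_{j+n}=-u_j$ and $r_j=R_j(u_j)$. On an annulus around $D_j$ define
$$\sigma_j(\theta;u)=\int_0^{u_j}P(\theta;r,R_j(t))\cdot\nu_j\,dt .$$
Then $\sigma_{j+n}(\theta+\pi)=-\sigma_j(\theta)$. For $q\in\R^2$ there is a unique function $S(\theta;q,u)$, holomorphic outside the discs, such that
\begin{itemize}
\item[(i)] $S-\sigma_j$ extends holomorphically to $D_j$ for every $j$;
\item[(ii)] $S-q\cdot p$ is bounded as $|\Im\theta|\to\infty$;
\item[(iii)] $S(\theta+\pi)=-S(\theta)$.
\end{itemize}
Uniqueness is Liouville's theorem. For existence take
$$S=q\cdot p+\sum_j\frac1{4\pi i}\oint_{|\theta'-j\pi/n|=2\delta}\sigma_j(\theta')\cot\frac{\theta-\theta'}2\,d\theta'$$
outside the contours, and continue it inwards. The function $S$ is analytic in $(\varepsilon,q,u)$, and by uniqueness it is real for real $\theta$. We impose the $n$ real equations
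\begin{equation}\label{hod}
E_j(q,u):=\partial_\theta(S-\sigma_j)\big|_{\theta=\theta_j(r)}=0,\qquad j=0,\dots,n-1 .
\end{equation}
Note that $E_{j+n}=-E_j$. For $\varepsilon=0$ we have $P=p$, $S=q\cdot p$ and $E_j=q\cdot\nu_j-u_j$.

\subsection{The solution is doubly periodic}

\begin{Lemma}\label{per}
For $\gamma\in\Gamma$, the functions $E_j$ do not change under $q\mapsto q+\gamma$, $u_i\mapsto u_i+\gamma\cdot\nu_i$.
\end{Lemma}
\begin{proof}
Since $\gamma\cdot\nu_i\in L_i\Z$, the point $r$ does not change. The function $\sigma_j$ increases by $(\gamma\cdot\nu_j)(\widehat P\cdot\nu_j)$, where
$$\widehat P=\int_0^1P(\theta;r,1+\varepsilon\cos2\pi t)\,dt$$
is the same for all $j$. Now
$$\gamma\cdot\widehat P=(\gamma\cdot\nu_j)(\widehat P\cdot\nu_j)+(\gamma\cdot e_j)(\widehat P\cdot e_j).$$
By (P0) and (P1), $S+\gamma\cdot\widehat P$ satisfies (i)--(iii) for the new data, so it is the new $S$. Thus $S-\sigma_j$ changes by $(\gamma\cdot e_j)(\widehat P\cdot e_j)$, whose derivative at $\theta_j$ vanishes by (P1).
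\end{proof}

Substitute $u_j=q\cdot\nu_j+v_j$. By Lemma \ref{per}, \eqref{hod} becomes an analytic equation for $v\in\R^n$ with parameters $\varepsilon$ and $q\in\R^2/\Gamma$. For $\varepsilon=0$ it reads $v=0$. The implicit function theorem gives an analytic solution $v(q,\varepsilon)=O(\varepsilon)$ on the whole torus.

So $r$ is an analytic function on the torus. We put $g_\varepsilon=\rho(r)^2|dq|^2$, and we let $F$ be the homogeneous polynomial of degree $n$ in momenta that equals $F_r(\theta)$ on unit covectors. Since $\rho^n=\frac1{2n}\sum_j(-1)^jF_r(j\pi/n)=\frac1n\sum_{j<n}r_j+O(\varepsilon^2)$, we obtain \eqref{model}.

\subsection{The function $F$ is an integral of least degree}

Regard $S$ as a function of $\theta$ and $q=(q_1,q_2)$. Let
$$\nabla_i=\partial_{q_i}-(F_{q_i}/F_\theta)\,\partial_\theta$$
be the derivative along the level sets of $F$. By (P0), $\nabla_iP=0$ for fixed $s$. We claim that $\nabla_iS=p_i$.

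Outside the discs $F_\theta\neq0$, so $\nabla_iS$ is holomorphic there. Near $D_j$,
$$\nabla_i\sigma_j=(\partial_{q_i}u_j)\,P(\theta;r,r_j)\cdot\nu_j ,$$
which extends to $D_j$ by (P2). The function $\nabla_i(S-\sigma_j)$ also extends, because by \eqref{hod} the simple zero of $F_\theta$ is cancelled.

Near each end of the cylinder, $S-q\cdot P(\theta;r,1)$ is a bounded holomorphic function that depends analytically on $q$, and $F_{q_i}/F_\theta$ is bounded. Hence $\nabla_iS-P_i$ is bounded there, and so is $\nabla_iS-p_i$. Thus $\nabla_iS-p_i$ is bounded and holomorphic on the cylinder, and odd under $\theta\mapsto\theta+\pi$. So it vanishes.

Consequently, for real $\theta$ outside the discs, the level sets of $F$ in $\{H=\frac12\}$ are locally graphs of the closed forms $dS$. Such graphs are invariant under the geodesic flow. So the polynomial $\{H,F\}$ vanishes on an open subset of every fibre, and $F$ is an integral.

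Let $F'$ be an integral of degree $<n$, and let $\varepsilon\ne0$. For large nonreal $c$ the roots of $F=c$ are nowhere real sections over the torus. By Lemma \ref{sect}, $dF\wedge dF'=0$ on an open set of nonreal $\theta$, and hence for all $\theta$.

The functions $r_j$ are analytic and nonconstant, so all $dr_j$ are nonzero on a dense set of $q$. At such $q$ we have $dF\neq0$ at the $2n$ points $\theta_j$, and therefore $F'_\theta=0$ at these points. A trigonometric polynomial of degree $<n$ with $2n$ critical points is constant. So $F'$ is constant on every fibre of the unit level, hence on the whole level, and it is trivial. Theorem \ref{exist} is proved.

\section{Global theory: critical values, caustics and sheets}\label{glob}
\subsection{Notation, conventions, and the plan of the proofs}

From now on $g$ is a nonflat metric on the torus $T^2$, and $F$ is a nontrivial integral, regarded as a function on $Y$. In the Riemannian case we take $F$ of least degree. In signature $(+,-)$ we take $F$ of even degree, squaring it if necessary. In both cases $F$ is real on $Y_\R$.

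We call $F$ \emph{regular at $\lambda=\infty$} over a connected open set $W$ if
$$F=c_++a\lambda^{d_+}(1+O(\lambda^{-2}))$$
there, with $d_+\ne0$, a constant $c_+$ (zero if $d_+>0$), and a nowhere vanishing $a$. Regularity at $\lambda=0$ is defined in the same way, with leading term $b\,(f/\lambda)^{d_-}$ and constant $c_-$. We call $F$ \emph{regular} if both hold. Then at least one of $d_\pm$ is positive. In the Riemannian case the top coefficient is holomorphic by \eqref{chain}, hence constant \cite{Kol}, so $F$ is regular over $T^2$.

Let $\Crit=\{F_\lambda=0\}\subset Y$; we call its points \emph{critical}. At a critical point the differential $d_qF$ along the base is well defined. By \eqref{X} it annihilates the vector $g^{-1}p$.

We call $F$ \emph{tame} if it is nonconstant on every fibre and there is a compact set $\Delta\subset\R$ of measure zero with the following property. For every $\eta>0$, the set
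$$\Crit_\eta=\{p\in\Crit\mid\dist(F(p),\Delta)\ge\eta\}$$
splits into countably many relatively open and closed \emph{pieces}. On each piece $F$ is bounded, and it is proper over the complement of a finite set. If $F$ is regular over $T^2$, then $\Crit$ is compact and $F$ is tame. We shall see in \S\ref{spiral} that $F$ is always tame, and in this section we assume it.

The plan is as follows.
\begin{enumerate}
\item In this section we view the complex level sets of $F$ as closed $1$-forms. Their periods are holomorphic in the level, except for jumps caused by closed caustics. If all caustics are homologous, one period is a linear integral.
\item In \S\ref{reg} we assume that $F$ is regular over $T^2$. The homology classes of the caustics generate a finite reflection group, which determines the degree of $F_0$.
\item In \S\ref{spiral} we treat the remaining metrics of signature $(+,-)$.
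\end{enumerate}

\subsection{Nonreal critical points have constant values}

\begin{Lemma}\label{nonreal}
$F$ is locally constant on $\Crit\setminus Y_\R$.
\end{Lemma}
\begin{proof}
At a nonreal critical point, $d_qF$ is a multiple of $\lambda\,dx-(f/\lambda)\,dy$. So it is zero or a real isomorphism $T_qT^2\to\C$. The orientation of this isomorphism depends only on the sign of $|\lambda|^2-f$ in the Riemannian case, and of $\Im\lambda^2$ in signature $(+,-)$.

We first show that a nonreal regular value $c$ of $F:Y\to\C$ is not taken on $\Crit$. Let $\Im c>\eta$; the lower half-plane is similar. Take a piece of $\Crit_\eta$, and in it the points with $\Im F>\eta$ and with one fixed sign. Consider the Brouwer degree of $(F,\lambda F_\lambda)$ at $(c',0)$, on a neighbourhood that isolates these points. By properness it is defined, and independent of $c'$, on the connected set $\{\Im c'>\eta\}$ minus finitely many points. It is zero for large $c'$.

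Now take a critical point on the level $c$. Near it,
$$F-c=d_qF(q-q_0)+\alpha(\lambda-\lambda_0)^m+\dots,\qquad m\ge2,\ \alpha\ne0,$$
and $d_qF$ is an isomorphism. So $q-q_0=O(|\lambda-\lambda_0|^m)$ on $\{F=c\}$, and there $F_\lambda\sim m\alpha(\lambda-\lambda_0)^{m-1}$. The point is therefore isolated, with local degree $\pm(m-1)$, and the sign is the same for all such points. Hence there are none, provided $c$ is outside the finite exceptional sets. So the values of $F$ on $\Crit$ form a set of measure zero in $\C$, by Sard's theorem.

Let $p_0$ be a nonreal critical point over $q_0$. Let $r_i(q)$ be the values, counted with multiplicity, at the critical points close to $p_0$. The polynomial $\prod(t-r_i(q))$ is smooth in $q$. On an open dense set the $r_i$ are themselves smooth, with $dr_i=d_qF$. If $dr_i\ne0$, then the values of $r_i$ fill an open set, which is impossible. So the polynomial is constant near $q_0$, and all $r_i$ equal $F(p_0)$.
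\end{proof}

\subsection{Real critical points form closed caustics}

We call $c\in\R$ \emph{generic} if it is a regular value of $F|_{Y_\R}$ and is not a value of $F$ on $\Crit\setminus Y_\R$. We also require that it lies outside $\Delta$, outside the finite exceptional sets for rational $\eta$, and differs from the constants $c_\pm$. Almost every $c$ is generic. If $\Crit$ is compact, the next lemma shows that the generic levels form an open set.

\begin{Lemma}\label{caustic}
On a generic level, $F_{\lambda\lambda}\neq0$ at all critical points. Each component of $\Crit\cap F^{-1}(c)$ is a closed curve. It projects to an immersed curve $C$ tangent to the direction $g^{-1}p$, and $\oint_Cp\ne0$.
\end{Lemma}
\begin{proof}
Let $p$ be a critical point on this level. It is real and $d_qF\ne0$ there. Follow the geodesic $p(t)$ through it, and let $s$ be a real coordinate on the fibre of $Y_\R$ centred at $p(t)$. Differentiating \eqref{X} in $\lambda$ shows that $\cX F_\lambda$ at $p$ is, up to a nonzero factor, the derivative of $F$ in the direction orthogonal to $g^{-1}p$. This is nonzero. Hence
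$$F=c+\alpha s^m+\beta ts+O(|s|^{m+1}+|t|s^2+t^2|s|),\qquad\alpha\beta\ne0 .$$
Suppose $m\ge3$. For one sign of $t$ there is then a nonreal critical point with $s^{m-1}\sim-\beta t/(m\alpha)$, depending continuously on $t$. Its value $c+(1-\frac1m)\beta ts(1+o(1))$ is not constant, which contradicts Lemma \ref{nonreal}. So $m=2$.

The critical value is thus a smooth real function $r(q)$ with $dr=d_qF\neq0$, and $C$ is locally $\{r=c\}$. The component is compact by tameness. Since $g^{-1}(p,p)=1$, the modulus of $\oint_Cp$ is the length of $C$.
\end{proof}

We call these curves \emph{caustics}. They persist for nearby levels. When $q$ crosses a caustic, two roots of $F=c$ merge and change from real to nonreal or back.

\subsection{Sheets and their periods}

Let $W$ be the torus or an open annulus, and let $F$ be regular over $W$. By Lemma \ref{nonreal}, the set $E$ of nonreal critical values on a fibre is the same finite set for all $q\in W$. For $c\notin\R\cup E$ the roots of $F=c$ form a finite covering of $W$.

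This covering is trivial. Indeed, along a fixed loop and for large $c$, the roots are close to those of $a\lambda^{d_+}=c$ or $b(f/\lambda)^{d_-}=c$, which are not permuted; and a half-plane minus $E$ is connected. We call the resulting sections \emph{sheets}. They are closed $1$-forms, locally holomorphic in $c$. We denote by $I(k)$ the cohomology class of a sheet $k$, and by $I_\gamma(k)$ its period along $\gamma\in H_1(W)$.

As $c$ tends to a real $c_0\ne c_\pm$ within a half-plane, each sheet converges locally uniformly. This holds because the roots cluster near the distinct roots at $c_0$. The limits are the \emph{upper} and \emph{lower boundary sheets}. They and their periods are continuous in $c_0$.

Assume that every caustic meeting $W$ lies in $W$. A boundary sheet $k$ at a generic level is \emph{folded} if it contains a critical point. It then contains the whole corresponding curve of Lemma \ref{caustic}. Since $k$ is a section, its caustics are disjoint embedded curves. They carry nonzero periods, so they are not contractible. Hence they all have the same homology class $\pm\gamma$, which we call the \emph{class} of $k$. The period $I_\gamma(k)$ is real, or, in signature $(+,-)$, possibly purely imaginary.

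Let $k$ be an upper boundary sheet, and let $q$ lie off its caustics. We denote by $k^q$ the lower boundary sheet through $k(q)$. The two coincide on the component of the complement of these caustics that contains $q$. If $k$ is unfolded, then $k^q$ is the analytic continuation of $k$ across the real axis. If $k$ has class $\gamma$, this component contains a loop of class $\gamma$, so
\begin{equation}\label{cont}
I_\gamma(k^q)=I_\gamma(k).
\end{equation}

\subsection{If all caustics are homologous, there is a linear integral}

\begin{Lemma}\label{one}
Suppose that all folded sheets have class $\pm\gamma$. Then there is a real Killing field $K$ on $W$ such that the $\gamma$-period of the sheet through $p$ equals $p(K)$.
\end{Lemma}
\begin{proof}
Call this period $A(p)$ and fix a fibre. There $A$ is holomorphic off $F^{-1}(\R\cup E)$ and locally bounded. It has continuous boundary values on both sides of each arc of $F^{-1}(\R)$. By \eqref{cont} these agree almost everywhere, hence everywhere. By Morera's theorem and removal of isolated singularities, $A$ is holomorphic on $\C^*$.

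By regularity, a sheet that is close to an end over one point is comparably close to it along a fixed loop. So $A=O(|\lambda|+|\lambda|^{-1})$. Also $A(-p)=-A(p)$ and $A(\bar p)=\overline{A(p)}$. Thus $A$ is a real linear function of $p$. On an open set it is a function of $F$, so it is an integral.
\end{proof}

\section{Proof of Theorem \ref{riem} and the main step in the proof of Theorem \ref{lor}}\label{reg}

In this section $F$ is regular over $T^2$. By \eqref{chain}, $a=a(x)$ and $b=b(y)$, so we can choose $x,y$ such that $a$ and $b$ are constant. Then $dx,dy$ are global closed forms, $T^2=\R^2/\Gamma$, and we identify $I(k)$ with a constant covector.

For all large complex $c$ we have $I(k)=\ell(k)+o(1)$. Here the \emph{leading covector} $\ell(k)$ is $\zeta\,dx$ with $a\zeta^{d_+}=c$, or $\zeta\,dy$ with $b\zeta^{d_-}=c$. It determines $k$. A class $\gamma$ of a folded sheet satisfies $dx(\gamma)\ne0\ne dy(\gamma)$, because caustics are transversal to the null directions.

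Suppose first that there is at most one class $\pm\gamma$. If there is none, take any non-null $\gamma\in\Gamma$. Lemma \ref{one} gives a Killing field $K$, which is nonzero by the asymptotics of $I$. By Lemma \ref{sect} every integral is constant on the sheets, so it commutes with $p(K)$. By Lemma \ref{killing}, $\cA(g)=\R[H,p(K)]$.

In the rest of this section there are at least two classes.

\subsection{The classes of caustics generate a finite reflection group}

Let $s_\gamma$ be the reflection of the flat metric $dxdy$ that fixes $\gamma$.

\begin{Lemma}\label{refl}
Let $\gamma$ be a class. Then $d_+=d_-$. For every sheet $k$ there is exactly one other sheet $s_\gamma k$ on the same level with the same germ $I_\gamma$. The map $s_\gamma$ commutes with analytic continuation and with complex conjugation, and $\ell(s_\gamma k)=s_\gamma\ell(k)$. If $k$ is folded with class $\gamma$, then $s_\gamma k$ is the second sheet through each of its caustics.
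\end{Lemma}
\begin{proof}
Take the two upper boundary sheets through a caustic of class $\gamma$. For all nearby real levels, both have $\gamma$-period $\oint_Cp$. So their germs $I_\gamma$ coincide. Continue them to large $c$.

Two distinct sheets at the same end have different asymptotics of $I_\gamma$. So our sheets lie at opposite ends, $d_+=d_-$, and their leading covectors are exchanged by $s_\gamma$. Going around $c=\infty$ permutes the sheets at each end cyclically. So every sheet near $\infty$ has such a partner, and it is unique by the asymptotics. By continuation the same holds for all sheets. The remaining claims follow from uniqueness.
\end{proof}

The group $\cG$ generated by the reflections $s_\gamma$ acts freely on the leading covectors, and hence on the sheets of a level. So it is dihedral of finite order $2m$, with $m\ge2$. In signature $(+,-)$, a rotation of finite order is $\pm1$. There $m=2$, and $-1\in\cG$ acts by $k\mapsto-k$.

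\subsection{The group preserves the set of folded sheets}

In the Riemannian case we call a sheet \emph{outer} if $|\lambda|^2>f$ on it, and \emph{inner} otherwise. Boundary sheets inherit these names. Conjugation and each $s_\gamma$ exchange outer and inner sheets. For sheets $k,k'$ with coordinates $\lambda,\lambda'$ we have
\begin{align*}
k\wedge\bar k&=(|\lambda|^2-f^2|\lambda|^{-2})\,dz\wedge d\bar z,\\
(k-k')\wedge\overline{(k-k')}&=|\lambda-\lambda'|^2(1-f^2|\lambda\lambda'|^{-2})\,dz\wedge d\bar z .
\end{align*}
The integrals of these forms depend only on the periods. Passing to the limit, we get two facts.
\begin{itemize}
\item[(O1)] A boundary sheet with real periods is everywhere real.
\item[(O2)] If two outer boundary sheets have the same period along some $\delta\in\Gamma\setminus\{0\}$, then over each point they coincide or are both real.
\end{itemize}

\begin{Lemma}\label{folded}
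If $k$ is folded, then so is $wk$ for every $w\in\cG$.
\end{Lemma}
\begin{proof}
Let $k$ have class $\gamma$. In signature $(+,-)$ its orbit is $\{\pm k,\pm s_\gamma k\}$, and we are done.

In the Riemannian case we may assume that $k$ is outer and upper. Suppose that $l=s_\delta k$ is unfolded for a class $\delta$. Then $\delta\ne\pm\gamma$. We work on a small interval of generic levels.

The sheet $l$ is everywhere real or nowhere real. In the first case $I_\delta(k)=I_\delta(l)$ and $I_\gamma(k)$ are both real. Then $k$ is real by (O1), which is false. So $l$ is nowhere real, and it continues to an inner lower sheet $l'$. Then $k^*=s_\delta l'$ is outer and lower, and $I_\delta(k^*)=I_\delta(k)$.

By (O2), $k^*=k$ on the annuli where $k$ is nonreal, and $k^*$ is real on the other annuli. The nonreal annuli contain loops of class $\gamma$, so $I(k^*)=I(k)$ on our interval. Hence these two functions of $c$ glue to one holomorphic function $I$.

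Write $\lambda=\sqrt f e^{i\theta}$. A direct computation gives $k\wedge\partial_ck=-\mathrm{vol}_g/F_\theta$. So the cup product $I\wedge\partial_cI$ equals $-\int\mathrm{vol}_g/F_\theta$. Near a caustic $|F_\theta|\ge\const\cdot|r(q)-\Re c|^{1/2}$, so we may pass to the limit from both half-planes. This gives
$$\int_{T^2}\Bigl(\frac1{F_\theta(k)}-\frac1{F_\theta(k^*)}\Bigr)\mathrm{vol}_g=0 .$$
The integrand vanishes on the nonreal annuli. On the real annuli $F_\theta(k)<0<F_\theta(k^*)$, because both sheets are limits of sheets with $\Im\theta<0$, one upper and one lower. This is a contradiction.
\end{proof}

\subsection{The algebra of integrals is generated by $H$ and an integral of degree $m$}

\begin{Lemma}\label{gen}
$\cA(g)=\R[H,F_0]$ for an integral $F_0$ of degree $m$.
\end{Lemma}
\begin{proof}
We first show that, at a generic level, $k\mapsto k^q$ takes $\cG$-orbits to $\cG$-orbits. If the orbit consists of unfolded sheets, this follows by analytic continuation. Otherwise all its sheets are folded, by Lemma \ref{folded}. For such a sheet $k$ of class $\gamma$, \eqref{cont} gives $I_\gamma(k^q)=\pm I_\gamma(\bar k)$ on an interval of levels. The minus sign occurs only in signature $(+,-)$. By Lemma \ref{refl}, $k^q\in\cG\bar k$, and the claim follows.

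For $p\in Y$ over $q$, let $k$ be the sheet through $p$ and put
$$Q(p)=\frac1m\sum_{w\in\cG}\lambda\bigl((wk)(q)\bigr)^m .$$
By the claim and the argument of Lemma \ref{one}, $Q$ is holomorphic on each fibre. The rotations in $\cG$ multiply $dx$ by $m$-th roots of unity. Hence $Q\sim\lambda^m$ at $\infty$, and $Q\sim\const\cdot(f/\lambda)^m$ at $0$ with a nonzero constant. So $Q$ is a Laurent polynomial with smooth coefficients. It has degree $2m$ as a rational function, and its general fibres are the $\cG$-orbits.

It follows that $F=\Phi_q(Q)$, where $\Phi_q$ is a polynomial of some degree $N$ with constant leading coefficient. Adding to $Q$ a function of $q$, we remove the term of degree $N-1$. Then
$$0=\cX F=\Phi_q'(Q)\,\cX Q+\lambda\,(\partial_y\Phi_q)(Q)+\frac f\lambda\,(\partial_x\Phi_q)(Q).$$
The last two terms have poles of order at most $m(N-2)+1$, while $\Phi'_q(Q)$ has poles of order $m(N-1)$. Since $m\ge2$, the Laurent polynomial $\cX Q$ vanishes at both ends. So $\cX Q=0$. Up to an additive constant $Q$ has the parity of $m$, so it comes from a complex integral of degree $m$.

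Let $F'$ be any integral. It is constant on sheets by Lemma \ref{sect}. It takes equal values on two sheets through a common caustic, so by continuation it is $\cG$-invariant. Hence $F'=\Psi_q(Q)$ for a polynomial $\Psi_q$. The equation $\cX F'=0$ says that $(d_q\Psi_q)(Q)$ annihilates $g^{-1}p$. The points $p$ of a general orbit span the complexified cotangent space, so $\Psi_q$ does not depend on $q$.

In particular, the real and imaginary parts of the complex integral above are affine functions of $Q$. We take a nonconstant one as $F_0$. Restoring homogeneity with powers of $H$ proves the lemma.
\end{proof}

\subsection{The crystallographic restriction}

Let $g$ be Riemannian. Since $F$ has least degree $n$, Lemma \ref{gen} gives $m=n$. So $\cG$ is simply transitive on the $2n$ sheets of a level.

\begin{Lemma}\label{allreal}
There is $c_1\in\R$ such that all roots of $F=c_1$ are real over every point.
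\end{Lemma}
\begin{proof}
Fix $q$. On the part $|\lambda|^2\ge f$ of the fibre, let $h(p)=\Im I(k)$, where $k$ is the outer sheet through $p$. We claim that $h$ is continuous there.

It suffices to compare the boundary values on the two sides of $F^{-1}(\R)$ at nonreal points of generic levels. The finitely many vertices cause no difficulty, since the sectors around a vertex are successively adjacent. For unfolded sheets the two values agree. Let $k$ be folded with class $\gamma$. Then $s_\gamma k=\bar k$ on the annuli where $k$ is nonreal, and $s_\gamma k$ is real on the other annuli. Hence
\begin{equation}\label{pair}
\Im I(s_\gamma k)=-\Im I(k),\qquad k^q=\overline{s_\gamma k}\quad\text{if $k(q)$ is nonreal}.
\end{equation}
This proves the claim.

On the real circle, at generic levels, $h$ is zero or annihilates a class. So $h$ maps the circle into a finite union of lines through the origin. Since $h(-p)=-h(p)$, it has a zero on the circle. Thus there are generic levels $c^{(i)}\to c_1$ and somewhere real boundary sheets $k_i$, say upper ones, with $\Im I(k_i)\to0$.

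Suppose some $k_i$ is unfolded. Then it is real, so $k_i^q=\bar k_i$. Therefore $(wk_i)^q=\overline{wk_i}$ for all $w\in\cG$, and all sheets of that level are real.

Otherwise all sheets of the levels $c^{(i)}$ are folded. For each of them and each class $\delta$,
$$|\Im I(s_\delta k)|\le\const\cdot|\Im I(k)| .$$
If the class of $s_\delta k$ is $\pm\delta$, this follows from \eqref{pair}. If not, $\Im I(s_\delta k)$ vanishes on that class and equals $\Im I_\delta(k)$ on $\delta$. So $\Im I\to0$ on all $2n$ sheets. By (O1), all sheets of the level $c_1$ are real.
\end{proof}

By Rolle's theorem, all critical points of $F$ are then real. Those with value greater than $c_1$ are nondegenerate maxima on the circle. So a nonreal root at a level $c>c_1$ stays simple and nonreal as $c$ increases.

Suppose there is a folded sheet at a level $c>c_1$. By Lemma \ref{folded}, all $n$ outer upper sheets of this level are folded. Let $k$ be one of them, with class $\gamma$. By \eqref{pair}, $k$ and $s_\gamma\bar k$ pass through the same nonreal point, and they keep doing so as $c\to+\infty$. Hence $s_\gamma\overline{\ell(k)}=\ell(k)$, that is, $\gamma$ is parallel to $\Re\ell(k)$.

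So the classes occurring above $c_1$, if there are any, are exactly the directions of $\Re(\zeta\,dz)$ with $a\zeta^n>0$. In the same way, those occurring below $c_1$ are the directions with $a\zeta^n<0$.

For odd $n$, either family consists of all $n$ mirrors of $\cG$. For even $n$, one family generates a group of order $n$ only, so both families occur. In either case all $n$ mirrors contain vectors of $\Gamma$, and $\Gamma$ is of type $n$.

For $n\ge4$, four consecutive mirrors have cross-ratio $4\cos^2(\pi/n)$, which must be rational. This forces $n=4$ or $n=6$. Theorem \ref{riem} is proved.

\section{Spiralling null geodesics and the final step of the proof of Theorem \ref{lor}}\label{spiral}

Let $g$ have signature $(+,-)$. Let $\cF$ and $\cF'$ be the foliations $x=\const$ and $y=\const$. We study $\cF$ and the end $\lambda=\infty$; the case of $\cF'$ and $\lambda=0$ is symmetric.

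We use the classical description of smooth oriented foliations of the torus \cite{HH}. Either all leaves are dense, or the closed leaves form a nonempty compact set of parallel curves. In the second case each complementary component is an annulus, in which every leaf spirals to the boundary in both directions. We call these \emph{spiral annuli}.

\subsection{The integral along a closed leaf}

\begin{Lemma}\label{twist}
Along a closed leaf of $\cF$ we have $F=c_++a\lambda^{-2j}(1+O(\lambda^{-2}))$, with $j\ne0$, a constant $c_+$, and a nowhere vanishing $a$. If $j>0$ and the holonomy has derivative $1$, then $dA_0=0$ along the leaf.
\end{Lemma}
\begin{proof}
Let the leaf be $x=0$, $y\in[0,1]$, and let $\mu>0$ be the derivative of its holonomy. Put $t=\lambda^{-2}$. By \eqref{X}, $F$ is constant along the solutions of
$$dx/dy=ft,\qquad dt/dy=-2f_xt^2 .$$
This system is smooth at $t=0$. Its return map preserves $\{t=0\}$ and has linear part
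$$(x,t)\mapsto(\mu(x+Tt),\mu^2t),\qquad T=\int_0^1f\,dy\ne0 .$$
The lowest homogeneous term of the Taylor--Laurent series of $F$ in $x,t$ is invariant under this linear map. For $\mu=1$ it is therefore a multiple of $t^j$. For $\mu\ne1$ it is a multiple of $(x+\frac T{1-\mu}t)^{2j}t^{-j}$ with $j\ge0$.

If $j=0$, we subtract this constant $c_+$ and repeat the argument. The remaining series is nonzero by \eqref{chain} and (FT). In all cases the lowest term contains $t^j$ with a nonzero coefficient. The flow identifies the transversals, so $j$ and $c_+$ are the same at all points of the leaf. If $\mu=1$ and $j>0$, the series contains no monomial $x$, which gives the last claim.
\end{proof}

\subsection{The integral is regular away from the boundaries of spiral annuli}

\begin{Lemma}\label{ends}
\begin{itemize}
\item[(a)] If $\cF$ has no spiral annuli, then $F$ is regular at $\infty$ over $T^2$.
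\item[(b)] Let $U$ be a spiral annulus. Then $F$ is regular at $\infty$ over $U$, with $d_+>0$. Along sequences of critical points over $U$ with $\lambda\to\infty$, the values of $F$ are bounded and accumulate only in a finite set.
\item[(c)] If $\cF$ has spiral annuli, then $A_i=0$ for all $i>0$ on every closed leaf. Moreover, $F$ is regular at $\infty$ over each component of the interior of the union of the closed leaves.
\end{itemize}
\end{Lemma}
\begin{proof}
By \eqref{chain}, the top nonzero coefficient $A_d$ is constant along leaves. If the leaves are dense, it vanishes nowhere. If $d=0$, it is constant, and we subtract it and pass to the next coefficient, using (FT).

Now let $V$ be a connected open union of closed leaves, and put $T(x)=\oint f\,dy$. Integrating \eqref{chain} with $i=d-2$ over the leaves gives
\begin{equation}\label{aT}
A_dT^d=\const .
\end{equation}
So again $A_d$ vanishes nowhere, and it is constant if $d=0$. Thus $F$ is regular at $\infty$ over $V$. This proves (a).

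(b) Consider one end of $U$. Near the boundary leaf, let $y\in\R/\Z$ be a first integral of $\cF'$, directed so that the leaves approach the boundary as $y$ grows. The sign of $f$ plays no role here. Let $h$ be the return map on the transversal $y=0$, with $h(0)=0$ and $h(x)<x$, and put $\mu=h'(0)$.

Take a compact interval $J$ of positive $x$ that contains a fundamental domain of $h$, and use $(x,y)\in J\times[0,\infty)$ as coordinates. For $y\in[0,1]$ and $m\in\mathbb N$,
\begin{equation}\label{scale}
f(x,y+m)=f(h^mx,y)\,(h^m)'(x),\qquad A_i(x,y+m)=A_i(h^mx,y)\,(h^m)'(x)^{-i}.
\end{equation}
The functions $f(\cdot,y)$ and $A_i(\cdot,y)$ on the right are smooth up to $x=0$.

Fix $x_0\in J$, and put $\eta_m=(h^m)'(x_0)$ and $\zeta_m=(h^m-h^m(x_0))/\eta_m$. We use the standard distortion estimate. We have
$$\log\zeta_m'(x)=\sum_{i<m}\bigl(\log h'(h^ix)-\log h'(h^ix_0)\bigr),$$
and the intervals $h^iJ$ have finite total length. So $\log\zeta_m'$ is bounded and $\sum\eta_m<\infty$. By induction on the order, each derivative of the $i$-th term is $O(\eta_i)$. Hence $\zeta_m$ converges in $C^\infty$ to a coordinate $\zeta$, and $\zeta\circ h=\mu\zeta+\beta$ for a constant $\beta$. The function $\kappa=(\mu-1)\zeta+\beta=\zeta\circ h-\zeta$ has no zeros.

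By \eqref{scale}, every $C^r(J)$-norm of $f(\cdot,y)$ is integrable over $y\in[0,\infty)$. By \eqref{chain} and descending induction on $i$, the coefficient $A_i(\cdot,y)$ converges in $C^\infty(J)$ to a limit $B_i$ as $y\to\infty$. By \eqref{scale}, $B_i=0$ for $i<0$, and $A_i$ vanishes on the boundary leaf for $i>0$.

For $i\ge0$ we have
$$A_i(x,m)\,\zeta_m'^{\,i}=\eta_m^{-i}A_i(h^mx_0+\eta_m\zeta_m,\,0).$$
The $(i+1)$-st derivative of the right side with respect to $\zeta_m$ is $O(\eta_m)$. So $B_i\zeta'^{\,i}=P_i(\zeta)$ for a polynomial $P_i$. By \eqref{scale}, $P_i(\mu\zeta+\beta)=\mu^iP_i(\zeta)$, and hence $P_i=\varphi_i\kappa^i$ with a constant $\varphi_i$. Thus
$$\sum_{i\ge0}A_i\lambda^i\ \longrightarrow\ \Phi(\kappa\lambda/\zeta'),\qquad\Phi(t)=\sum\varphi_it^i .$$

The top coefficient of $F$ on $U$ does not depend on $y$, so it equals its limit. If $\Phi$ were constant, $F$ would therefore be constant over $U$, contrary to (FT). So $F$ is regular at $\infty$ over $U$, with $d_+=\deg\Phi>0$.

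Take critical points over $U$ that go to infinity in the global coordinate $\lambda$. Their base points tend to $\partial U$. The negative powers of $\lambda$ contribute $o(1)$ to $F$ and to $\lambda F_\lambda$. So the values of $F$ accumulate only in $\{\Phi(t)\mid t\Phi'(t)=0\}$. This proves (b).

(c) The leaves bounding spiral annuli are dense in the boundary of the union of the closed leaves. So $A_i=0$ on this boundary for $i>0$. Each component $V$ of the interior has a nonempty boundary, so \eqref{aT} rules out $d>0$ on $V$. Regularity over $V$ was shown above.
\end{proof}

If neither foliation has spiral annuli, then \S\ref{reg} applies. Suppose from now on that $\cF$ has spiral annuli, and let $\gamma$ be the class of its closed leaves.

If $\cF'$ also has spiral annuli, its closed leaves are disjoint from those of $\cF$. Indeed, over a common point $F$ would be constant by (c), contrary to Lemma \ref{twist}. So these leaves also have class $\pm\gamma$.

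Let $Z$ be the union, over both foliations, of the boundaries of the sets of closed leaves. It is closed and nowhere dense. Each component $W$ of $T^2\setminus Z$ is an annulus of class $\gamma$, and $F$ is regular over $W$.

\subsection{The integral is tame}

By Lemmas \ref{twist} and \ref{ends}, $F$ is nonconstant on every fibre. Let $\Delta$ be the set of values of $A_0$ on the closed leaves of those foliations that have spiral annuli. It is compact. It has measure zero by Lemma \ref{twist} and Sard's theorem, since the leaves with $\mu\ne1$ are isolated.

Fix $\eta>0$. By (c), for every large $R$ there is a neighbourhood $\cN$ of the closed leaves of $\cF$ such that
\begin{equation}\label{barrier}
\dist(F,\Delta)<\eta\quad\text{for $|\lambda|\ge R$ over the closed leaves, and for $|\lambda|=R$ over }\cN .
\end{equation}
If $\cF'$ has spiral annuli, we choose $\cN'$ in the same way, with $|\lambda|\le1/R$.

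For each spiral annulus $U\subset\cN$, the part of $\Crit_\eta$ over $U$ with $|\lambda|>R$ is one piece. We do the same for $\cN'$. The rest of $\Crit_\eta$ is one more piece. By \eqref{barrier}, all pieces are relatively open and closed.

A sequence in $\Crit_\eta$ with $\lambda\to\infty$ approaches the closed leaves of $\cF$, and by \eqref{barrier} it eventually lies over spiral annuli. Only finitely many spiral annuli are not contained in $\cN$. So within one piece such a sequence meets finitely many of them. The same holds for $\lambda\to0$. By Lemma \ref{ends}(b), $F$ is tame.

\subsection{There is a global Killing field}

\begin{Lemma}
No caustic meets $Z$.
\end{Lemma}
\begin{proof}
Suppose a caustic $C$ meets $Z$. Since $C$ is transversal to both foliations, it has nonzero intersection number with $\gamma$. So it meets every closed leaf of class $\pm\gamma$.

For $c$ in the upper half-plane, close to the level of $C$, the two merging roots give closed forms $k_1,k_2$ along $C$. As in Lemma \ref{refl}, they have the same period along $C$. Fix such a $c$ and choose $\eta<\Im c$. Choose $R$ so large that $1/R<|\lambda|<R$ on $k_1$ and $k_2$.

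Now move $c$ to infinity within $\{\Im c>\eta\}$. By \eqref{barrier}, the roots cannot cross $|\lambda|=R$ over $\cN$, nor $|\lambda|=1/R$ over $\cN'$. So they stay in a compact subset of $Y$ while $c$ is bounded. By Lemma \ref{nonreal}, the critical values that they can meet form a discrete set, which we avoid.

As $c\to\infty$, each $k_i$ tends uniformly to one end. This end is not $\lambda=\infty$, because $C$ meets $\cN$. So it is $\lambda=0$, and for the same reason $\cF'$ has no spiral annuli. By Lemma \ref{ends}(a), we can make $b$ constant, so that $dy$ is a global closed form. The two periods are then asymptotic to $\zeta_i\oint_Cdy$, where $\zeta_1\ne\zeta_2$ are roots of $b\zeta^{d_-}=c$. Since $\oint_Cdy\ne0$, they differ. This is a contradiction.
\end{proof}

Lemma \ref{one} now applies to each annulus $W$. It gives a Killing field $K$ on $T^2\setminus Z$ such that $p(K)$ is the $\gamma$-period of the sheet through $p$.

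Take a leaf in $Z$, say of $\cF$. By Lemma \ref{twist}, for nonreal $c$ close to $c_+$ the equation $F=c$ has large simple roots that close up along the leaf. They extend to closed forms on a neighbourhood of the leaf. Their periods are asymptotic to $\oint f\,dy/\lambda$, so they are nonzero.

Choose two such forms $k_1,k_2$, on different levels, that are pointwise linearly independent. The equations $k_i(K)=I_\gamma(k_i)$ have constant right sides. They extend $K$ smoothly across the leaf and show that $K\ne0$. So $K$ is a nonzero Killing field on $T^2$, and $F$ commutes with $p(K)$.

The same argument applies to the square of any other nontrivial integral. It gives a multiple of the same field $K$. Indeed, two independent Killing fields would force constant curvature, and hence flatness by the Gauss--Bonnet theorem. By Lemma \ref{killing}, $\cA(g)=\R[H,p(K)]$.

\subsection{Return to the original surface}\label{descent}

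We have proved Theorem \ref{lor} on the finite cover chosen in \S\ref{local}. It remains to take invariants of the deck group.

If $F_0$ is linear, deck transformations send it to $\pm F_0$. The invariants are then $\R[H,F_0]$ or $\R[H,F_0^2]$.

If $F_0$ is quadratic, it comes from Lemma \ref{gen}, and deck transformations send it to $\pm F_0+\const\cdot H$. On $Y$ we have $F_0=a\lambda^2+A_0+b(f/\lambda)^2$. It has real critical points, namely over the caustics, so $ab>0$. Thus $F_0$ has the same sign on all nonzero null covectors, and the minus sign is impossible. Since the deck group is finite, the constant is zero. So $F_0$ descends, and Theorem \ref{lor} is proved.

\begin{thebibliography}{99}\small
\bibitem{BN} I. K. Babenko, N. N. Nekhoroshev, \emph{On complex structures on two-dimensional tori admitting metrics with nontrivial quadratic integral}, Math. Notes 58 (1995).
\bibitem{BM1} M. Bialy, A. E. Mironov, \emph{Rich quasi-linear system for integrable geodesic flows on 2-torus}, Discrete Contin. Dyn. Syst. 29 (2011), 81--90.
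\bibitem{BM2} M. Bialy, A. E. Mironov, \emph{Cubic and quartic integrals for geodesic flow on 2-torus via a system of the hydrodynamic type}, Nonlinearity 24 (2011); arXiv:1101.3449.
\bibitem{BP} J. Bohr, G. P. Paternain, \emph{The transport Oka--Grauert principle for simple surfaces}, J. \'Ec. polytech. Math. 10 (2023).
\bibitem{BKF} A. V. Bolsinov, V. V. Kozlov, A. T. Fomenko, \emph{The Maupertuis principle and geodesic flows on the sphere arising from integrable cases in the dynamics of a rigid body}, Russian Math. Surveys 50 (1995), 473--501.
\bibitem{BuM} K. Burns, V. S. Matveev, \emph{Open problems and questions about geodesics}, arXiv:1308.5417.
\bibitem{HH} G. Hector, U. Hirsch, \emph{Introduction to the geometry of foliations, Part A}, Vieweg, 1981.
\bibitem{HMS} K. Heil, A. Moroianu, U. Semmelmann, \emph{Killing tensors on tori}, arXiv:1610.02009.
\bibitem{He} J. Henheik, \emph{Deformational rigidity of integrable metrics on the torus}, arXiv:2210.02961.
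\bibitem{Kio} K. Kiyohara, \emph{Compact Liouville surfaces}, J. Math. Soc. Japan 43 (1991), 555--591.
\bibitem{Kol} V. N. Kolokoltsov, \emph{Geodesic flows on two-dimensional manifolds with an additional first integral that is polynomial in the velocities}, Math. USSR-Izv. 21 (1983), 291--306.
\bibitem{KD} V. V. Kozlov, N. V. Denisova, \emph{Polynomial integrals of geodesic flows on a two-dimensional torus}, Mat. Sb. 185 (1994), no. 12, 49--64.
\bibitem{Kr} I. M. Krichever, \emph{The $\tau$-function of the universal Whitham hierarchy, matrix models and topological field theories}, Comm. Pure Appl. Math. 47 (1994), 437--475.
\bibitem{KM} B. Kruglikov, V. S. Matveev, \emph{The geodesic flow of a generic metric does not admit nontrivial integrals polynomial in momenta}, Nonlinearity 29 (2016), 1755--1768.
\bibitem{M} V. S. Matveev, \emph{Pseudo-Riemannian metrics on closed surfaces whose geodesic flows admit nontrivial integrals quadratic in momenta, and proof of the projective Obata conjecture for two-dimensional pseudo-Riemannian metrics}, J. Math. Soc. Japan 64 (2012); arXiv:1002.3934.
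\bibitem{Sh} V. A. Sharafutdinov, \emph{Killing tensor fields on the 2-torus}, arXiv:1411.4741; \emph{Killing tensor fields of third rank on a two-dimensional Riemannian torus}, arXiv:2011.09603.
\bibitem{T} I. A. Taimanov, \emph{On first integrals of geodesic flows on a two-torus}, Proc. Steklov Inst. Math. 295 (2016), 225--242.
\bibitem{Ts} S. P. Tsarev, \emph{The geometry of Hamiltonian systems of hydrodynamic type. The generalized hodograph method}, Math. USSR-Izv. 37 (1991), 397--419.
\end{thebibliography}
\end{document}
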